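\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
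\newcommand{\con}{\mathrm{con}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\flop}{\mathsf{F}}
\newcommand{\FF}{\mathsf{FF}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{\textsc{Noncommutative twists and flops in arbitrary dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donovan and Wemyss proved that, for a flopping curve in a Gorenstein terminal $3$-fold, the twist around its universal noncommutative deformation is an autoequivalence inverse to the flop--flop functor. We prove this in every dimension, for all flopping contractions of smooth varieties whose fibres have dimension at most one. The result extends to local complete intersections that are generically smooth along the contracted curves.

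Earlier results of this kind in higher dimension assume that the base has hypersurface double points. Our main step removes this assumption: a variety with a crepant resolution whose fibres have dimension at most one has only compound Du Val singularities. It follows that the flop of such a resolution is again smooth, and that the two are derived equivalent.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A flop is expected to induce derived equivalences in both directions, and their composition is typically not the identity. For $3$-folds, this composition is described by the noncommutative deformations of the flopping curves. The description makes sense in any dimension when the fibres are curves, but its proofs rely on knowing the singularities of the base.

In the first part of this paper we determine those singularities. In the second part we deduce the description of the flop--flop functor, with no assumption on the equations of the base.

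\subsection{Background on $3$-folds}
Throughout, a \emph{contraction} is a projective birational morphism $f\colon X\to Y$ of normal Gorenstein quasi-projective varieties, with fibres of dimension at most one, such that $\RR f_*\cO_X=\cO_Y$ and $f^*\omega_Y\cong\omega_X$. It is \emph{flopping} if it is an isomorphism in codimension one. When $X$ is smooth, a contraction is just a projective crepant resolution with fibres of dimension at most one.

Let $f$ be a flopping contraction with flop $X^+\to Y$. The kernel $\cO_{X\times_YX^+}$ gives a functor $\flop$ from $X$ to $X^+$ and a functor $\flop'$ in the other direction. We put $\FF:=\flop'\circ\flop$. For Gorenstein terminal $3$-folds these are equivalences \cite{B,C}.

Suppose that such a $3$-fold is projective, and that $f$ contracts an irreducible curve. Donovan and Wemyss deform the sheaf $\cO_{\PP^1}(-1)$ over noncommutative bases, and obtain a universal sheaf $\cE$ over the contraction algebra. Their main result \cite[1.5]{DW1} is that the twist $T_\cE$ around $\cE$ is an autoequivalence, inverse to $\FF$. Reducible curves are treated in \cite{DW2}. The geometric input is Reid's theorem that $Y$ has compound Du Val singularities, which are hypersurfaces.

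\subsection{Known results in higher dimension}
Van den Bergh \cite{V} constructs derived equivalences in any dimension, assuming that $Y$ has canonical hypersurface singularities of multiplicity two. Under the same assumption, Bodzenta and Bondal \cite{BB} prove that $\flop$ is an equivalence, and for affine $Y$ they identify $\FF$ as a spherical cotwist. This is the closest result to ours.

The contraction algebra and the twist are defined in much greater generality in \cite{DW3,DW4}, where the twist is shown to be an equivalence under further hypotheses. Donovan \cite{D} constructs symmetries for certain crepant contractions to hypersurfaces. Barbacovi \cite{Ba} shows that a flop--flop functor is an inverse twist once the flop functors are known to be equivalences. Tilting bundles in relative dimension one are also studied in \cite{T}. To our knowledge, it was not known whether the assumption on $Y$ in \cite{V,BB} can be removed, even for smooth $4$-folds.

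\subsection{Singularities of the base}
A point is \emph{compound Du Val} (cDV) if a general surface section through it is smooth or Du Val. Our first result extends Reid's theorem.

\begin{thm}[=\ref{cDV}]\label{cDV intro}
Let $X\to Y$ be a contraction, where $X$ is smooth of any dimension. Then $Y$ has only cDV singularities.
\end{thm}

In particular, every fibre is a fibre of a partial crepant resolution of a Du Val singularity. So, as for $3$-folds \cite{KaM,Ka}, its components have multiplicity at most six. The theorem is also a case of Shokurov's expectation \cite{S} that an $n$-dimensional singularity of minimal log discrepancy $n-1$ is cDV.

\subsection{New autoequivalence results}
We allow the following singularities. Write $T^1_X:=\sExt^1(\Omega_X,\cO_X)$.

\begin{defin}\label{admissible}
A contraction $f\colon X\to Y$ is \emph{admissible} if $X$ is a local complete intersection, and $f^*f_*T^1_X\to T^1_X$ is surjective.
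\end{defin}

The second condition holds whenever no contracted curve lies in the singular locus of $X$, since then the support of $T^1_X$ is finite over $Y$. Hence all contractions of smooth varieties, and of Gorenstein terminal $3$-folds, are admissible.

In higher dimension the contraction algebra is a sheaf of algebras $\Lambda_\con$ on $Y$, with a universal sheaf $\cE$ on $X$. We recall these, and the twist $T_\cE$, in \S\ref{twist section}. Our main result is the following.

\begin{thm}[=\ref{flop exists}, \ref{flop functor}, \ref{main}]\label{main intro}
Let $f\colon X\to Y$ be an admissible flopping contraction, of any dimension. Then its flop $X^+\to Y$ exists and has fibres of dimension at most one, and $\flop$ and $\flop'$ are equivalences. Moreover:
\begin{itemize}
\item There is a functorial triangle
$\RR f_*\RR\sHom(\cE,-)\Lotimes_{\Lambda_\con}\cE\to\mathrm{Id}\to T_\cE\to$.
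\item $T_\cE$ is an autoequivalence of $\Db(\coh X)$.
\item $T_\cE$ and $\FF$ are mutually inverse.
\end{itemize}
If $X$ is smooth, then so is $X^+$.
\end{thm}

Thus the Bondal--Orlov conjecture \cite{BO} holds for every flop of a smooth variety whose flopping contraction has fibres of dimension at most one. We also show in \ref{spherical} that $\cE$ is perfect and that $\Lambda_\con$ is Cohen--Macaulay of codimension three.

For singular $X$, the theorem is not simply a verification of the hypothesis of \cite{BB}. Already in dimension three, the base can have any multiplicity, and need not have rational singularities (\ref{cone example}).

\subsection{Necessity of the hypotheses}
Neither condition in \ref{admissible} can be deleted. In \ref{toric example} we give a $3$-fold flop in which each side satisfies exactly one of them, and neither flop functor is an equivalence. We do not claim that admissibility is necessary in every example (see \ref{BB remark}), and we say nothing about fibres of dimension two or more.

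\subsection{Strategy}
In \S\ref{versal section} we embed the contraction in a smooth one with no further deformations. The idea of passing to a smooth total space is due to Chen \cite{C}. After this step, every abstract deformation of a curve in a fibre is realised in the nearby fibres.

In \S\ref{irreducible section} we treat irreducible fibres. As in Kawamata's work on $3$-folds \cite{Ka}, we build the fibre by adding one copy of $\cO_{\PP^1}(-1)$ at a time. In higher dimension this process could go wrong in finitely many ways. Some are excluded by counting functions, in the spirit of Mori \cite{M} and Ando \cite{A}. The others are excluded by deforming them to reducible curves, which lie in fibres that are known by induction.

In \S\ref{general section} we treat reducible fibres. We flop one curve at a time and follow a tilting bundle, as Wemyss does for $3$-folds \cite{W}. This bounds the Betti numbers of the residue field, which forces the base to be a hypersurface. In \S\ref{twist section} we prove \ref{main intro}.

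\subsection{Conventions}
Varieties are over $\CC$, or over an algebraically closed extension $k$ of $\CC$. We also use the word contraction after base change to a local ring of $Y$, or to its strict henselisation or completion. Regular rings count as hypersurfaces, and a \emph{double point} is a hypersurface of multiplicity at most two. We write $\add M$ for the summands of finite sums of $M$. If $X$ and $X^+$ are isomorphic in codimension one, the \emph{transform} $G^+$ of a reflexive sheaf $G$ is the reflexive sheaf that agrees with $G$ on the common open set.

\section{Contractions and Tilting Bundles}

\subsection{Tilting bundles}
Let $X\to\Spec R$ be a contraction. Since $H^2$ vanishes on quasi-coherent sheaves, $H^1$ is right exact. We use this without comment. For instance, $H^1$ vanishes on globally generated sheaves.

Let $\fV(X)$ be the category of globally generated vector bundles $P$ with $H^1(P^\vee)=0$. Call $P\in\fV(X)$ a \emph{generator} if $\det P$ is ample and $\cO_X\in\add P$. We need the following results of Van den Bergh \cite[\S\S3.2--3.5]{V}.
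\begin{enumerate}
\item[(V1)] If $P$ is a generator, then $\fV(X)=\add P$, both $P$ and $P^\vee$ are tilting bundles, and $H^0(P)$ is maximal Cohen--Macaulay. Over a quasi-projective base, there is a bundle that is a generator over every affine open.
\item[(V2)] Let $R$ be complete local with algebraically closed residue field $k$, and let $C$ be the scheme-theoretic closed fibre. Then $H^0(\cO_C)=k$, and the curves $\Gamma_1,\dots,\Gamma_r$ in $C$ are copies of $\PP^1$. Taking degrees gives $\operatorname{Pic}X\cong\mathbb Z^r$, and line bundles of non-negative degrees are globally generated.
\item[(V3)] In the setting of (V2), $\fV(X)$ has exactly $r+1$ indecomposable objects. Every non-zero coherent sheaf with no cohomology has a quotient $\cO_{\Gamma_i}(-1)$.
\end{enumerate}
The statements in (V2) also hold when $R$ is strictly henselian.

\begin{lemma}\label{V lemma}
\begin{enumerate}
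\item If $P\in\fV(X)$ and $\cO_X^a\to P$ is surjective on sections, with kernel $K$, then $K^\vee\in\fV(X)$.
\item In the setting of \textup{(V2)}, let $V$ be a vector bundle with $H^1(V)=H^1(V^\vee)=0$ that is nef on each $\Gamma_i$. Then $V\in\fV(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $H^1(K)=0$, and $K^\vee$ is a quotient of $\cO_X^a$.\\
(2) The cokernel of $H^0(V)\otimes\cO_X\to V$ has no cohomology. It has no quotient $\cO_{\Gamma_i}(-1)$, so it vanishes by (V3).
\end{proof}

\subsection{Flops over double points}
Let $f\colon X\to Y$ be a flopping contraction and let $L$ be $f$-ample. The flop is $X^+=\Proj\bigoplus_{m\geq0}f_*L^{-m}$, when this algebra is finitely generated. Equivalently, it is a small projective modification of $Y$ on which the transform of $L^{-1}$ is relatively ample. Finite generation descends from the completion of a local ring, and a small modification spreads out to a neighbourhood. So existence can be checked on the completions at closed points.

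The next construction is due to Koll\'ar \cite{K}, and part (2) is due to Van den Bergh \cite[\S4.3]{V}.

\begin{lemma}\label{involution}
Let $f\colon X\to\Spec R$ be a flopping contraction, where $R=S[x]/(x^2-g)$ and $S$ is a power series ring over $k$. Let $\sigma(x)=-x$, and let $X^+$ be the scheme $X$ with structure map $\sigma\circ f$.
\begin{enumerate}
\item The transform of a line bundle $L$ is isomorphic to $L^{-1}$. In particular $X^+$ is the flop.
\item If $P$ is a generator of $\fV(X)$, then $(P^\vee)^+$ is a generator of $\fV(X^+)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For any divisor $D$ on $\Spec R$, the divisor $D+\sigma D$ is pulled back from $S$, so is principal.\\
(2) Put $N=H^0(P)$, so that $N^*=H^0(P^\vee)$. Since $N$ is free over $S$, the sequence
\[
0\to\sigma^*N\to R\otimes_SN\to N\to0
\]
shows that $\sigma^*N$ is a syzygy of $N$. Hence $\sigma^*N\in\add N^*$ by \ref{V lemma}(1). Dualising and applying $\sigma^*$ gives $\add\sigma^*N=\add N^*$. Now $\sigma^*N$ is the module of sections of a generator on $X^+$, and a reflexive sheaf on $X^+$ is determined by its module of sections.
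\end{proof}

\subsection{Hypersurface bases}
The following reduces \ref{cDV intro} to a statement about embedding dimension. For the two halves of the proof, compare \cite{IR} and \cite[1.14]{R}.

\begin{lemma}\label{hypersurface}
Let $f\colon X\to Y$ be a contraction with $X$ smooth, and let $y$ be a closed point at which $Y$ is a hypersurface. Then $y$ is cDV, and so is a double point. The fibre over $y$ is a closed subscheme of a surface with at worst Du Val singularities.
\end{lemma}
\begin{proof}
Put $n=\dim X$. A divisorial valuation centred at $y$ has centre of codimension at least $n-1$ on $X$, so has log discrepancy at least $n-1$. Write $Y=\{F=0\}$ in a smooth germ $A$. By inversion of adjunction \cite{EMY}, $Y$ and $(A,Y)$ have the same minimal log discrepancy at $y$.

Suppose that $y$ is not cDV. By the recognition of Du Val singularities \cite[4.25]{KM}, up to units and in suitable formal coordinates, one of the following holds:
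\begin{itemize}
\item $\ord F\geq3$;
\item $F=x_1^2+G$ with $\ord G\geq4$;
\item $F=x_1^2+x_2^3+x_2G+H$ with $\ord G\geq4$ and $\ord H\geq6$.
\end{itemize}
Give $(x_1,x_2)$ the weights $(1,1)$, $(2,1)$ or $(3,2)$ respectively, and the other variables weight one. This valuation has log discrepancy at most $n-2$ for $(A,Y)$, a contradiction.

Now let $S$ be a general surface section through $y$, and put $S'=f^{-1}(S)$. Near $y$, the map $S'\to S$ is an isomorphism away from the fibre over $y$. So $S'$ is an integral complete intersection surface, and $\omega_{S'}=f^*\omega_S$. As $S$ is Du Val, a generator of $\omega_S$ is a regular form on the normalisation of $S'$. Hence the conductor of $S'$ is trivial. So $S'$ is normal and crepant over $S$, and thus is Du Val.
\end{proof}

We apply \ref{hypersurface} at non-closed points by extending the ground field to an algebraic closure of the residue field.

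\section{Reduction to Versal Contractions}\label{versal section}

\begin{defin}
A contraction $f\colon X\to Y$ is \emph{versal} if $X$ is smooth and $\RR^1f_*T_X=0$.
\end{defin}

A versal contraction is flopping. Indeed, $Y$ is Du Val in codimension two, so an exceptional divisor would contain a contracted curve whose normal bundle has a summand $\cO(-2)$.

\begin{prop}\label{versal model}
Let $X\to Y$ be an admissible contraction, and let $\widehat X\to\Spec\widehat R$ be its base change to the completion at a closed point. Then there is a versal contraction $\cX\to\cY$, a closed point of $\cY$ with completed local ring $\fR$, and a regular sequence $\mathbf s$ in $\fR$, such that
\[
\widehat R\cong\fR/(\mathbf s)\qquad\text{and}\qquad\widehat X\cong\cX\times_\cY\Spec\widehat R .
\]
\end{prop}
\begin{proof}
We may assume that $Y=\Spec R\subset\mathbb A^e$, and that the point is the origin.

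\emph{Step 1: a formal deformation.} Since $T^1_X$ is globally generated, $H^1(T^1_X)=0$. The local-to-global spectral sequence then shows that $\Ext^2(\Omega_X,\cO_X)=0$, and that $\Ext^1(\Omega_X,\cO_X)\to H^0(T^1_X)$ is surjective. Choose $R$-module generators $\xi_1,\dots,\xi_m$ of $\Ext^1(\Omega_X,\cO_X)$. They generate the sheaf $T^1_X$.

As there are no obstructions, $\sum t_i\xi_i$ extends to compatible flat deformations of $X$ over the rings $\CC[t]/(t)^p$. An embedding $X\subset\PP^N\times\mathbb A^e$ lifts to all of them, because $H^2(\cO_X)=H^1(\cO_X)=H^1(\cO_X(1))=0$. Put $Q=\CC[[x,t]]$, where $x$ are the coordinates of $\mathbb A^e$. By Grothendieck's existence theorem we obtain a closed subscheme $X_Q\subset\PP^N_Q$, in which $\widehat X$ is cut out by the regular sequence $t$. Since the $\xi_i$ generate $T^1_X$, the Jacobian criterion shows that $X_Q$ is regular.

\emph{Step 2: algebraisation.} By Popescu's theorem \cite{P}, $Q$ is a filtered colimit of smooth $\CC[x,t]$-algebras $S$. A finite locally free resolution $\dots\to\cO\to\cO_{X_Q}$ descends to a complex on some $\PP^N_S$. Let $\cX\subset\PP^N_S$ be the subscheme defined by its last map.

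Let $\widehat S$ be the completion at the image of the closed point of $\Spec Q$. The map $\widehat S\to Q$ is surjective, and its kernel is generated by a regular sequence $u$. Modulo $u$ our complex is a resolution. By Nakayama's lemma it is a resolution over $\widehat S$, and $u$ is a regular sequence on $\cX\times_S\Spec\widehat S$ that cuts out $X_Q$. After shrinking $\Spec S$, the scheme $\cX$ is therefore smooth and connected, with fibres of dimension at most one.

Put $\cY=\Spec H^0(\cO_\cX)$ and $\mathbf s=(u,t)$. By base change, $\RR\Gamma(\cO_\cX)\Lotimes_S\widehat S/(\mathbf s)=\widehat R$. So, after shrinking again, $H^1(\cO_\cX)=0$, and $\cY$ has a single point over the chosen point of $\Spec S$. The sequence $\mathbf s$ is regular in its completed local ring $\fR$, with quotient $\widehat R$. In particular $\cY$ is Gorenstein there. The map $\cX\to\cY$ has connected fibres and some finite fibre, so it is birational. By adjunction $\omega_\cX$ has degree zero on the curves in the closed fibre, so it is trivial near that fibre. Thus $\cX\to\cY$ is a contraction.

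\emph{Step 3: versality.} On the formal completion along the closed fibre, the conormal sequence reads $0\to\cO_X^{|\mathbf s|}\to\Omega_\cX|_X\to\Omega_X\to0$. It gives an exact sequence
\[
\widehat R^{|\mathbf s|}\to\Ext^1(\Omega_X,\cO_X)\otimes_R\widehat R\to H^1(T_\cX|_{\widehat X})\to0 .
\]
The image of the first map contains every $\xi_i$, so the last group vanishes. By Nakayama's lemma, $H^1(T_\cX)=0$ after shrinking.
\end{proof}

\begin{lemma}\label{lifting}
Let $X\to Y$ be a versal contraction over $k$. Let $D$ be a flat projective curve over $k[[\ep]]$ with $H^0(\cO_D)=k[[\ep]]$, whose special fibre $D_0$ is a closed subscheme of the fibre over $y$. Then the geometric generic fibre of $D$ is a closed subscheme of a geometric fibre over a generisation of $y$.
\end{lemma}
\begin{proof}
Take $Y$ affine. The obstructions to extending $D_0\to X$ order by order lie in $H^1(T_X|_{D_0})=0$. The resulting formal map algebraises, and $D\to X\times\Spec k[[\ep]]$ is a closed embedding since it is so on $D_0$. The composition $D\to Y$ factors through $\Spec H^0(\cO_D)$.
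\end{proof}

\section{Irreducible Fibres}\label{irreducible section}

In this section we prove that $Y$ is a hypersurface at $y$, in the following situation.

\begin{setup}\label{setup}
Let $X\to Y$ be a versal contraction over $k$, of dimension $n$. Let $y$ be a closed point whose fibre $C$ is supported on a single curve $\Gamma\cong\PP^1$. Assume that $Y$ is a hypersurface at every generisation of $y$ whose geometric fibre is reducible.
\end{setup}

Until \ref{irreducible} we assume that $n\geq4$. We work over the completion of $R:=\cO_{Y,y}$. Write $E=\cO_\Gamma(-1)$, and let $L$ be the line bundle of degree one. Let $I_1$ be the ideal of $\Gamma$. By crepancy, the conormal bundle $I_1/I_1^2$ has degree two.

\subsection{Thickenings}
A \emph{thickening} $C_j$ is a subscheme of $X$ with ideal $I_j$, for which there is a chain $I_1\supset\dots\supset I_j$ with all $I_a/I_{a+1}\cong E$, and which is curvilinear at its generic point. The last condition means that there
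\[
I_a=(u^a,P_1,\dots,P_{n-2})\qquad(a\leq j)
\]
for some regular parameters $u,P_1,\dots,P_{n-2}$.

Since $H^0(\cO_{C_j})=k$, we have $C_j\subseteq C$ and $H^1(I_j)=0$. Let $\cI_j$ be the quotient of $I_j/I_1I_j$ by its torsion. It is a vector bundle on $\Gamma$ of rank $n-1$, and its summands have degree at least $-1$. The number of summands $E$ is $\dim\Hom(I_j,E)$. Let $\cP_j$ be the image of $I_j$ in $I_1/I_1^2$.

\begin{lemma}\label{chain}
Let $C_j$ be a thickening with $\dim\Hom(I_a,E)=1$ for all $a<j$.
\begin{enumerate}
\item If $\Hom(I_j,E)=0$, then $C=C_j$.
\item If $j\geq2$, then $\cP_j$ is nef.
\item The kernel of any non-zero $\phi\colon I_j\to E$ defines a thickening $C_{j+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ideal of $C_j$ in $C$ has no cohomology, so it vanishes by (V3).\\
(2) The bundle $\cI_{j-1}$ is the sum of $E$ and a nef bundle, and the image of $I_j$ in it is the nef summand. This summand surjects onto $\cP_j$.\\
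(3) The map $\phi$ is surjective since $H^1(I_j)=0$. The claim is clear for $j=1$. For $j\geq2$, the kernel of $\cI_j\to\cP_j$ is generically spanned by $u^j$. So $\phi(u^j)\neq0$ by (2), and $C_{j+1}$ is curvilinear.
\end{proof}

\subsection{Multiplication tables}
Choose sections $x_0,x_1$ of $L|_{C_j}$ that restrict to coordinates on $\Gamma$. The ring $\bigoplus_{m\geq0}H^0(C_j,L^m)$ is free over $k[x_0,x_1]$, with a basis $1,y_1,\dots,y_{j-1}$ in which $y_a$ has degree one and generates $(I_a/I_{a+1})\otimes L$. As $C_j$ is curvilinear, $y_ay_b$ is a combination of the $y_c$ with $c\geq a+b$, whose coefficients are linear forms in $x_0,x_1$. Moreover, the coefficient of $y_{a+1}$ in $y_1y_a$ is non-zero. Below, unlisted products are zero, and $\ell\neq0$ and $m$ denote linear forms.

\begin{lemma}\label{tables}
For suitable choices, $C_3$ is given by $y_1^2=x_0y_2$, and $C_4$ is one of the following:
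\begin{align*}
\textup{(I)}&\quad y_1^2=x_0y_2,&y_1y_2&=x_1y_3;\\
\textup{(II)}&\quad y_1^2=x_0y_2+x_1y_3,&y_1y_2&=x_0y_3;\\
\textup{(III)}&\quad y_1^2=x_0y_2,&y_1y_2&=x_0y_3.
\end{align*}
\begin{enumerate}
\item In type \textup{I}, any $C_6$ is given, for some $a,b\in k$, by
\begin{equation}\label{C6}
\begin{gathered}
y_1^2=x_0y_2+ax_1y_5,\qquad y_1y_2=x_1y_3+bx_0y_5,\\
y_2^2=x_1y_4,\qquad y_1y_3=x_0y_4,\qquad y_1y_4=y_2y_3=\ell y_5 .
\end{gathered}
\end{equation}
Any $C_5$ is given by the same table with $y_5=0$. If $\ell$ is proportional to neither $x_0$ nor $x_1$, then $C_6$ does not extend to a thickening $C_7$.
\item In type \textup{II}, any $C_5$ is given by
\begin{equation}\label{C5}
y_1^2=x_0y_2+x_1y_3,\qquad y_1y_2=x_0y_3+my_4,\qquad y_2^2=y_1y_3=\ell y_4 .
\end{equation}
If $\ell$ is not proportional to $x_0$, then $C_5$ does not extend to a thickening $C_6$.
\end{enumerate}
\end{lemma}
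\begin{proof}
The claim for $C_3$ is clear. For $C_4$, write $y_1y_2=\ell y_3$. We may take $\ell=x_1$ or $\ell=x_0$. After changing $y_2$ we have $y_1^2=x_0y_2+ax_1y_3$. If $\ell=x_1$, replacing $y_1$ by $y_1-\frac a2y_2$ gives I. If $\ell=x_0$, rescaling $x_1$ gives II or III.

(1) In $C_5$, expanding $y_1^2y_2$ in two ways gives $x_0y_2^2=x_1y_1y_3$. So we may scale $y_4$ to have $y_2^2=x_1y_4$ and $y_1y_3=x_0y_4$. After adding multiples of $y_4$ to $y_2$ and $y_3$, the other two relations are $y_1^2=x_0y_2+cy_2^2$ and $y_1y_2=x_1y_3+c'y_1y_3$. Replace $x_0$ by $x_0+cy_2$, and $x_1$ by $x_1+c'y_1$.

In $C_6$, the identity $x_0y_2^2=x_1y_1y_3$ lets us absorb the $y_5$-terms of $y_2^2$ and $y_1y_3$ into $y_4$. Expanding $y_1y_2^2$ gives $y_1y_4=y_2y_3$. Adding multiples of $y_5$ to $y_2$ and $y_3$ now gives \eqref{C6}.

In $C_7$, expanding $y_1^2y_4$ and $y_1y_2y_3$ would give $\ell y_1y_5=x_0y_2y_4=x_1y_3^2$. This element is $y_6$ times a non-zero quadratic form, which cannot have three distinct linear factors.

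(2) Absorb the $y_4$-terms of $y_1^2$ into $y_2$ and $y_3$. Expanding $y_1^2y_2$ then gives $y_2^2=y_1y_3$, and hence \eqref{C5}.

In $C_6$, write $y_1y_4=\alpha y_5$ and $y_2y_3=\beta y_5$, with $\alpha\neq0$. Expanding $y_1^2y_3$ gives $\ell\alpha=x_0\beta$, so $\alpha=cx_0$ and $\beta=c\ell$ with $c\neq0$. Expanding $y_1^2y_2$ gives $x_1\beta\equiv m\alpha$ modulo $x_0$. So $x_0$ divides $x_1\ell$, a contradiction.
\end{proof}

We call the following thickenings \emph{degenerate}: $C_4$ of type III, the curve \eqref{C5} with $\ell=x_0$, and the curves \eqref{C6} with $\ell=x_0$ or $\ell=x_1$. Here $\ell$ matters only up to scale. The linear parts of the tables show that all the other curves in \ref{tables} have embedding dimension at most three everywhere, and at most two away from finitely many points.

It remains to exclude the degenerate thickenings, and to show that $\dim\Hom(I_j,E)\leq1$ at each stage.

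\subsection{Counting functions}
Fix a closed point $x\in\Gamma$. Izumi's theorem \cite{Re} gives a constant $c$ such that $\ord_x(g)\leq c\,\ord_\m(g)$ for all $g\in R$. Hence, for any ideals $R_m\subseteq R\cap\m_x^{\lceil m/6\rceil}$,
\begin{equation}\label{Izumi}
\liminf_{m\to\infty}\ m^{-n}\dim_kR/R_m>0 .
\end{equation}

\begin{prop}\label{one map}
Let $C_j$ be as in \ref{chain}. Suppose that $j\leq3$, or that $j\leq5$ and $C_4$ has type \textup{I}. Then $\dim\Hom(I_j,E)\leq1$.
\end{prop}
\begin{proof}
Otherwise there is a surjection $I_j\to E^{\oplus2}$. Let $J$ be its kernel, and let $\cJ$ be the kernel of $\cI_j\to E^{\oplus2}$. Give $I_a$ weight $a$ for $a\leq j$, and give $J$ weight $j+1$. Let $\fa_m$ be the sum of all products of these ideals of total weight at least $m$. Checking at the generic point gives $\fa_a=I_a$ for $a\leq j$, and $\fa_{j+1}=J$. Put $\gr=\bigoplus_m\fa_m/\fa_{m+1}$. Since $H^1(\cO_X/\fa_m)=0$,
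\[
\dim_kR/(R\cap\fa_m)\leq\chi(\cO_X/\fa_m).
\]
We show that the right-hand side is at most $O(m^{n-1})$, which contradicts \eqref{Izumi}.

Suppose first that $j\geq2$. Call the point $x_0=0$ \emph{special} of order $r=2$ if $j\geq3$, and the point $x_1=0$ special of order $r=3$ if $j\geq4$. Let $D$ be the $\mathbb Q$-divisor on $\Gamma$ obtained from a divisor of degree $-1$ by adding $1/r$ times each special point. Put $\cS=\bigoplus_{a\geq0}\cO_\Gamma(\lfloor aD\rfloor)$. By \ref{tables}, $\cO_{C_j}=\cS/\cS_{\geq j}$.

Locally $\cS=\cO_\Gamma[v]$, except that at a special point $z=0$ it is $\cO_\Gamma[v,w]/(zw-v^r)$. Here $v$ has weight one, and $w$ has weight $r<j$. So the identification in degrees below $j$ extends to a map of algebras $\cS\to\gr$. The map $\cS_j\to\gr_j=E^{\oplus2}$ is injective by \ref{chain}(3). Let $\cT$ be its cokernel.

Put $K=\sum I_aI_b$, summed over $a,b\leq j$ with $a+b>j$. Locally, $I_j$ is generated by the monomials in $v,w$ of weight at least $j$, together with $n-2$ further elements. These are regular parameters, apart from $zw-v^r$ at a special point. Modulo $K$, a single monomial suffices. So $I_j/K$ is locally generated by $n-1$ elements, and therefore equals $\cI_j$. It is an extension of $\cP_j$ by $\cS_j$. If there are $s$ special points, the cokernel of $\cP_j\to I_1/I_1^2$ is the sum of $E$ and torsion of length $s$. Thus
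\[
\deg\cT=-2-\deg\cS_j,\qquad\deg\cJ=5-s+\deg\cS_j .
\]

Since $J/K=\cJ$, the algebra $\gr$ has a filtration whose associated graded is a quotient of
\begin{equation}\label{free}
\cS\otimes\Sym\cT\otimes\Sym\cJ ,
\end{equation}
with $\cT$ in weight $j$ and $\cJ$ in weight $j+1$. At the generic point of $\Gamma$, the $\fa_m$ are the monomial ideals for regular parameters of weights $(1,j,j+1,\dots,j+1)$. So the kernel of this quotient map is torsion, and $\chi(\gr_m)$ is at most the Euler characteristic of the weight $m$ part of \eqref{free}. The same holds for $j=1$, with $\cS=\cO_\Gamma$ in weight zero, $\cT=E^{\oplus2}$ and $\deg\cJ=4$.

For $j\geq2$ the sheaf $\Sym^b\cT$ has rank one and degree $b\deg\cT$, even if $\cT$ has torsion. Indeed, it is the cokernel of the injection $\cS_j\otimes\Sym^{b-1}E^{\oplus2}\to\Sym^bE^{\oplus2}$. Among the monomials in $n-1$ variables of weight below $m$, a variable of weight $\omega$ has mean exponent $m/(n\omega)+O(1)$. Riemann--Roch on $\Gamma$ therefore gives
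\[
\chi(\cO_X/\fa_m)\leq\kappa\,\delta\,m^n+O(m^{n-1}),\qquad
\delta:=\deg D+\frac{\deg\cT}{j}+\frac{\deg\cJ}{j+1},
\]
where $\kappa>0$, and the term $\deg D$ is omitted for $j=1$. The values are as follows.
\[
\begin{array}{cccccc}
\toprule
j&\deg D&\deg\cS_j&\deg\cT&\deg\cJ&\delta\\
\midrule
1&&&-2&4&0\\
2&-1&-2&0&3&0\\
3&-1/2&-2&0&2&0\\
4&-1/6&-1&-1&2&-1/60\\
5&-1/6&-2&0&1&0\\
\bottomrule
\end{array}
\]
In every case $\delta\leq0$, as required.
\end{proof}

In type II we use a filtration centred at a point of $\Gamma$ instead.

\begin{prop}\label{type II}
Let $C_4$ be as in \ref{chain}, and of type \textup{II}. Then no $C_5$ extending it is degenerate, and $\dim\Hom(I_4,E)\leq1$.
\end{prop}
\begin{proof}
As $H^1(I_4\otimes L)=0$, we may lift $x_0,x_1,y_1$ to sections of $L$ on $X$. Put $z=x_0/x_1$, $v=y_1/x_1$ and $u=v/z$. Fix a generator $e$ of $E$ on $\{x_1\neq0\}$, so that $e/z$ generates $E$ on $\{x_0\neq0\}$. By \eqref{C5}, a map $\phi\colon I_4\to E$ satisfies $\phi(u^4)=z^{-2}\ell(z,1)e$. So $\ell$ depends linearly on $\phi$, and is non-zero when $\phi$ is. It thus suffices to rule out a map $\phi$ with $\ell=x_0$.

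\emph{Step 1: coordinates.} Let $B_0$ and $B_\infty$ be the rings of the formal completion along $\Gamma$ on the charts $x_1\neq0$ and $x_0\neq0$, and let $B$ be the ring of the overlap. On the first chart, the conormal module of $\Gamma$ in $C_4$ is $k[z]y_1\oplus(k[z]/z^2)y_2$. So $\cP_4$ has degree one, and by \ref{chain}(2) it is $\cO(1)\oplus\cO^{n-3}$. Moreover we may write
\[
B_0=k[z][[v,w,t_1,\dots,t_{n-3}]],
\]
where $w$ restricts to $y_2$ on $C_4$ and $t_i\in I_4$. The element $\Phi=vw-z(v^2-zw)$ lies in $I_4$, and $\Phi,t_1,\dots,t_{n-3}$ give a frame of $\cP_4$ on this chart.

Change this frame by a matrix in $\mathrm{GL}_{n-2}(k[z])$ to obtain $P_1,\dots,P_{n-2}$, such that $\widetilde P:=(zP_1,P_2,\dots,P_{n-2})$ gives a frame on the other chart. Lift the latter frame to $P'_1,\dots,P'_{n-2}\in I_4B_\infty$. Then $B_\infty=k[z^{-1}][[u,P']]$, and in $B$ we have
\[
\widetilde P=P'+G,\qquad G_i\in(u^4)+I_1\cdot(P') .
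\]
Adding to $P'$ the terms of $G$ with non-positive powers of $z$ raises the $I_1$-adic order of such terms. Iterating, we may assume that $G$ involves only positive powers of $z$.

Let $h(z)$ be the coefficient of $u^4$ in $G_1$. Applying $\phi$ gives
\[
z\,\phi(P_1)=\phi(P_1')+z^{-1}h(z)e .
\]
Here $\phi(P_1)\in k[z]e$ and $\phi(P'_1)\in z^{-1}k[z^{-1}]e$. Comparing constant terms, $G_1$ has no term $zu^4$.

\emph{Step 2: weights.} Give $z$ and $u$ weight $1$, give $P'_1$ weight $6$, and give the other $P'_i$ weight $5$. Let $F^mB$ consist of the series all of whose monomials have weight at least $m$. By Step 1, every $G_i$ lies in $F^5B$, and $G_1\in F^6B$. So every $P_i$ lies in $F^5B$, and hence so do $\Phi$ and the $t_i$. Also $v=zu\in F^2B$, and
\[
w=z^{-2}(1+u/z)^{-1}(\Phi+zv^2)\in F^3B .
\]
Let $F^mB_0$ be the monomial ideals for the weights $(1,2,3,5,\dots,5)$ on $(z,v,w,t)$. We have shown that $F^mB_0\subseteq F^mB$.

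Since $H^1(\cO_X)=0$, we have $B=B_0+B_\infty$. So there is a surjection
\[
B_0/F^mB_0\to B/(B_\infty+F^mB),
\]
and $R/(R\cap F^mB_0)$ lies in its kernel. The target has a basis of the monomials in $z,u,P'$ that have weight below $m$ and are divisible by $z$. Hence the source and target both have dimension
\[
\frac{m^n}{n!\cdot6\cdot5^{n-3}}+O(m^{n-1}).
\]
The kernel has dimension $O(m^{n-1})$, which contradicts \eqref{Izumi}.
\end{proof}

\subsection{Deforming the degenerate thickenings}
So far we have used neither versality nor the assumption on nearby fibres. They exclude the three remaining curves.

\begin{prop}\label{degenerate}
$X$ contains no $C_4$ of type \textup{III}, and no curve \eqref{C6} with $\ell=x_0$ or $\ell=x_1$.
\end{prop}
\begin{proof}
In each case we deform the multiplication table over $k[[\ep]]$, keeping the same basis over $k[[\ep]][x_0,x_1]$. The geometric generic fibre will be reducible, and will not lie on any surface with Du Val singularities. This contradicts \ref{lifting}, \ref{setup} and \ref{hypersurface}.

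\emph{Case 1: type \textup{III}.} Put $y_i=x_0u^i$ with $u^4=\ep$. The generic fibre consists of four lines through a point, at which it has embedding dimension four.

\emph{Case 2: $\ell=x_0$.} Let $\mathfrak q\subset A:=k[[\ep]][x_0,x_1,y_1,y_2]$ be generated by
\[
Q_1=y_1^2-x_0y_2,\qquad Q_2=y_1y_2-\ep x_0^2,\qquad Q_3=y_2^2-\ep x_0y_1 .
\]
Then $A/\mathfrak q$ has basis $1,y_1,y_2$, and generically defines three concurrent lines. By Hilbert--Burch, the relations between the $Q_i$ are generated by
\[
y_2Q_1-y_1Q_2+x_0Q_3\qquad\text{and}\qquad\ep x_0Q_1-y_2Q_2+y_1Q_3 .
\]
Let $M$ be the free module over $k[[\ep]][x_0,x_1,u]/(u^3-\ep)$ on a generator $y_3$, and put $y_4=uy_3$ and $y_5=u^2y_3$. Let $y_1$ and $y_2$ act on $M$ by $x_0u$ and $x_0u^2$. Both relations are respected by
\[
\theta(Q_1)=ax_1y_5,\qquad\theta(Q_2)=x_1y_3+bx_0y_5,\qquad\theta(Q_3)=u\theta(Q_2)-u^2\theta(Q_1).
\]
So $\theta\colon\mathfrak q/\mathfrak q^2\to M$ defines a square-zero extension of $A/\mathfrak q$ by $M$. At $\ep=0$ this is \eqref{C6}.

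On the generic fibre set $x_1=1$, and let $\mathfrak n$ be the maximal ideal at which all other variables vanish. Give $x_0,y_1,y_2$ weight one and $y_3,y_4,y_5$ weight two. Multiplication does not lower weights, so the basis monomials of weight at least three span an ideal containing $\mathfrak n^3$. This ideal has colength $1+3+6=10$. But on a Du Val surface, the cube of a maximal ideal has colength at most nine.

\emph{Case 3: $\ell=x_1$.} Replacing $y_1$ by $y_1-\frac a2y_4$, we may take $a=0$. Consider the table
\begin{gather*}
y_1^2=x_0y_2+\ep x_1^2,\quad y_1y_2=x_1y_3+bx_0y_5,\quad y_1y_3=(1-b\ep)x_0y_4+\ep x_1y_2,\\
y_2^2=x_1y_4,\qquad y_1y_4=y_2y_3=x_1y_5,\qquad y_1y_5=y_3^2=\ep x_1y_4 .
\end{gather*}
Apart from $y_1^3$, the only triple products that do not vanish trivially are $y_1^2y_i$ for $i\geq2$, and $y_1y_iy_{i'}$ for $i,i'\in\{2,3\}$. Direct expansion shows that these are associative. The generic fibre is supported on the two lines $y_1^2=\ep x_1^2$.

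Set $x_0=1$. The resulting ring is graded, with $x_1,y_1$ of weight one, $y_2,y_3$ of weight two, and $y_4,y_5$ of weight three. Its Hilbert function begins $1,2,4,6$. The elements $x_1,y_1,y_3$ are independent in the cotangent space at the origin. If the curve lies on a Du Val surface, they therefore generate the ring, and we may take them as the ambient coordinates of that surface. The polynomial ring with weights $(1,1,2)$ also has Hilbert function beginning $1,2,4,6$. So the equation of the surface has weighted order at least $4=1+1+2$, and it is not Du Val.
\end{proof}

\subsection{The base is a hypersurface}

\begin{thm}\label{irreducible}
In the situation of \ref{setup}, $Y$ is a hypersurface at $y$.
\end{thm}
\begin{proof}
We use Reid's theorem that a Gorenstein canonical $3$-fold point over which there is no crepant divisor is cDV \cite[5.30, 5.35]{KM}. It applies to the base of any contraction of a smooth $3$-fold, so we may assume that $n\geq4$.

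Construct $C_1=\Gamma,C_2,\dots$ using \ref{chain}(3). By \ref{one map} and \ref{type II}, the hypothesis of \ref{chain} is preserved at each step. By \ref{type II} and \ref{degenerate}, no degenerate thickening occurs. By \ref{tables}, the process stops at some $j\leq6$, and then $C=C_j$ by \ref{chain}(1).

Hence $C$ has embedding dimension at most three everywhere, and at most two away from finitely many points. So the differentials of elements of $\m$ span a space of dimension at least $n-3$ at every point of $\Gamma$, and at least $n-2$ at all but finitely many. By a dimension count, $n-3$ general elements of $\m$ have independent differentials along all of $\Gamma$.

These elements cut out a smooth $3$-fold $X'$ near $\Gamma$, which surjects onto their zero locus $Y'\subset Y$. So $Y'$ has dimension three, and $X'\to Y'$ is a contraction by base change and adjunction. By Reid's theorem $Y'$ is a hypersurface at $y$, and therefore so is $Y$.
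\end{proof}

\section{Arbitrary Fibres}\label{general section}

\begin{thm}\label{versal hypersurface}
The base of a versal contraction has only hypersurface singularities.
\end{thm}
\begin{proof}
By a \emph{germ} we mean the base change $X\to\Spec R$ of a versal contraction to the strict henselisation at a point, closed or not. The tangent sheaf is always taken over $\CC$. We show that $R$ is a hypersurface for all germs, by induction on $n=\dim R$. Let $\Gamma_1,\dots,\Gamma_r$ be the curves in the closed fibre.

If $r=0$ then $R$ is regular. This covers $n\leq2$, since versal contractions are flopping. If $r=1$, extend the ground field to the residue field of $R$, and consider the resulting closed point. Its generisations with reducible fibre lie over non-closed points of $\Spec R$. So \ref{setup} holds by induction, and \ref{irreducible} applies. This settles all germs of dimension $n$ with $r=1$. Now let $r$ be arbitrary.

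\emph{Step 1: flopping one curve.} By (V2), a line bundle of degree zero on $\Gamma_i$ and one on the other curves is globally generated. It defines $\pi\colon X\to Z$ over $R$, with $Z$ normal, which contracts $\Gamma_i$ to a point $z$ and is an isomorphism over all other closed points. The theorem on formal functions gives $\RR\pi_*\cO_X=\cO_Z$ and $\RR^1\pi_*T_X=0$. Since $\omega_X$ is trivial, duality shows that $Z$ is Gorenstein and $\pi$ is crepant.

All of this is defined over an \'etale neighbourhood, so $\pi$ gives a germ at $z$ of dimension $n$ with one curve. By the case $r=1$ and \ref{hypersurface}, $z$ is a double point. So by \ref{involution} the flop $\pi'\colon X'\to Z$ exists. The infinitesimal neighbourhoods of $\Gamma_i$ and of the flopped curve are isomorphic as $\CC$-schemes. Hence $X'$ is regular and $\RR^1\pi'_*T_{X'}=0$. The reflexive sheaves $\pi_*T_X$ and $\pi'_*T_{X'}$ agree, so $H^1(T_{X'})=H^1(T_X)=0$. Thus $X'\to\Spec R$ is again a germ with $r$ curves.

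\emph{Step 2: following a bundle.} Call a vector bundle $V$ \emph{rigid} if $\cO\in\add V$ and $H^1(\sEnd V)=0$. On each $\Gamma_i$, its summands have degrees all in $\{0,1\}$ or all in $\{-1,0\}$. By \ref{V lemma}(2), either $V$ or $V^\vee$ lies in $\fV$ over the completion at $z$. By \ref{involution}(2), its transform $V'$ on $X'$ is a vector bundle with $\RR^1\pi'_*\sEnd V'=0$. Since $\pi'_*\sEnd V'=\pi_*\sEnd V$, the bundle $V'$ is rigid.

\emph{Step 3: termination.} Let $P$ be a generator of $\fV(X)$, and start with the rigid bundle $V=P^\vee$. As long as $\det V$ is negative on some curve, flop that curve and transform $V$. To see that this stops, put $M=(\det V)^2$, with transform $M'$. For each such flop $\RR^1\pi'_*M'=0$ and $\pi'_*M'=\pi_*M$. So there is an exact sequence
\[
0\to H^1(X',M')\to H^1(X,M)\to H^0(Z,\RR^1\pi_*M)\to0 .
\]
The middle term has dimension at most $n-3$ over $R$, because the contraction is flopping. The bundle $M$ has degree at most $-2$ on all curves contracted by $\pi$, so $\RR^1\pi_*M$ is supported on the whole image of the exceptional locus of $\pi$. This image is finite over $R$. It has dimension at least $n-3$, since a $K$-trivial smooth rational curve in a smooth $N$-fold moves in a family of dimension at least $N-3$. Hence the sum of the lengths of $H^1(X,M)$ at the primes of height three strictly decreases.

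\emph{Step 4: syzygies.} We reach a germ $X^+\to\Spec R$ on which $V=(P^\vee)^+$ is rigid with nef determinant, and so is nef on every curve. Now complete $R$. By \ref{V lemma}(2), $V\in\fV(X^+)$. Like $P$, it has $r+1$ distinct indecomposable summands, so $\fV(X^+)=\add V$ by (V3).

Put $N=H^0(P)$, so that $N^*=H^0(V)$, and write $\Omega$ for the minimal syzygy. Applying \ref{V lemma}(1) on $X$ and on $X^+$ gives
\[
\Omega N\in\add N^*,\qquad\Omega N^*\in\add N .
\]
Over a complete Gorenstein local ring, $\Omega$ takes indecomposable non-free maximal Cohen--Macaulay modules to indecomposable ones. Hence $N$ has bounded Betti numbers.

Let $x\in X$ be a closed point. As $X$ is regular and $P$ is tilting, $\cO_x$ lies in the thick subcategory generated by $P$. Applying $\RR\Gamma$, the residue field of $R$ lies in the thick subcategory generated by $N$, so it too has bounded Betti numbers. By Gulliksen's theorem \cite[\S8.1]{Av}, a local ring with this property is a hypersurface.
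\end{proof}

\begin{thm}\label{cDV}
Let $X\to Y$ be an admissible contraction.
\begin{enumerate}
\item $Y$ is a local complete intersection. It is a hypersurface at each closed point whose fibre contains a smooth point of $X$.
\item If $X$ is smooth, then $Y$ has only cDV singularities.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By \ref{versal model} and \ref{versal hypersurface}, $\widehat R=\fR/(\mathbf s)$, where $\fR$ is a hypersurface and $\mathbf s$ is a regular sequence. If $X$ is smooth at a point of the fibre, then $\mathbf s$ is independent in the cotangent space of $\cX$ at that point. It is then independent in the cotangent space of $\fR$, so $\widehat R$ is a hypersurface.\\
(2) This follows from (1) and \ref{hypersurface}.
\end{proof}

\section{Noncommutative Twist Functors}\label{twist section}

In this section $f\colon X\to Y$ is an admissible flopping contraction of dimension $n$.

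\subsection{Existence of the flop}

\begin{prop}\label{flop exists}
The flop $f^+\colon X^+\to Y$ exists, and is a flopping contraction. The variety $X^+$ is a local complete intersection, and is smooth if $X$ is. Over any affine open of $Y$, if $P$ is a generator of $\fV(X)$, then $(P^\vee)^+$ is a generator of $\fV(X^+)$.
\end{prop}
\begin{proof}
All of this may be checked over the completion $\widehat R$ at a closed point. If $X$ is smooth, apply \ref{cDV}(2) and \ref{involution}.

In general, take $\widehat R=\fR/(\mathbf s)$ as in \ref{versal model}, and write $\cX\to\Spec\fR$ for the completed versal contraction. By \ref{cDV}(2), $\fR$ is a double point, so \ref{involution} gives a flop $\cX^+$. Both $\cX$ and $\cX^+$ are small resolutions, so both are isomorphisms exactly over the regular locus of $\fR$.

Put $\widehat X^+=\cX^+\times_\fR\Spec\widehat R$. It maps isomorphically to $\Spec\widehat R$ away from a subset of dimension at most $n-3$, and has fibres of dimension at most one. So it has dimension $n$, and $\mathbf s$ is a regular sequence on $\cX^+$. It follows that $\widehat X^+$ is a local complete intersection, isomorphic to $\widehat X$ in codimension one, and hence normal. By base change and adjunction, $\widehat X^+\to\Spec\widehat R$ is a flopping contraction.

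By (V2), an ample line bundle on $\widehat X$ extends to one on $\cX$. Its transform on $\cX^+$ is anti-ample, and restricts to the transform on $\widehat X^+$. So $\widehat X^+$ is the flop. Finally, generators of $\fV(\cX)$ and $\fV(\cX^+)$ restrict to generators of $\fV(\widehat X)$ and $\fV(\widehat X^+)$. The last claim thus follows from \ref{involution}(2) and (V1).
\end{proof}

By (V1), it follows that $G\mapsto(G^\vee)^+$ exchanges $\fV(X)$ and $\fV(X^+)$. This is the only property used below, and it is symmetric in $X$ and $X^+$.

\subsection{The twist}
Choose a bundle $\cV=\cO_X\oplus\mathcal N$ whose dual is a generator over every affine open of $Y$, and put $\Lambda=f_*\sEnd\cV$. The functors $\RR f_*\sHom(\cV,-)$ and $-\Lotimes_\Lambda\cV$ are inverse equivalences between $\Db(\coh X)$ and $\Db(\coh\Lambda)$, and likewise for quasi-coherent sheaves \cite[\S3.3]{V}.

Let $I\subset\Lambda$ be the ideal of endomorphisms that factor, locally on $Y$, through a sum of copies of $\cO_X$. Following \cite{DW1,DW4}, put
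\[
\Lambda_\con:=\Lambda/I,\qquad\cE:=\Lambda_\con\Lotimes_\Lambda\cV,\qquad
T_\cE:=\RR\sHom_\Lambda\big(I,\RR f_*\sHom(\cV,-)\big)\Lotimes_\Lambda\cV .
\]
The completion of $\Lambda_\con$ at a closed point is Morita equivalent to the noncommutative deformation algebra of the sheaves $\cO_{\Gamma_i}(-1)$ on the fibre, and $\cE$ corresponds to the universal family \cite{DW3}.

We will use the following form of the projection formula. Let $\Psi$ be a composition of derived pullbacks, tensor products and pushforwards over $Y$. Then
\begin{equation}\label{projection}
M\Lotimes_\Lambda\Psi(\cV)\xrightarrow{\sim}\Psi(M\Lotimes_\Lambda\cV)
\end{equation}
naturally in $M$. Indeed, the claim is local on $Y$, both sides commute with direct sums, and it holds for $M=\Lambda$.

\subsection{The flop functors}
Let $p$ and $q$ be the projections from $X\times_YX^+$, so that $\flop=\RR q_*\mathbf Lp^*$.

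\begin{prop}\label{flop functor}
Over an affine open of $Y$, if $G^\vee\in\fV(X)$ then $\flop(G)\cong G^+$. The functor $\flop$ is an equivalence $\Db(\coh X)\to\Db(\coh X^+)$. The corresponding statements hold for $\flop'$.
\end{prop}
\begin{proof}
Let $Y=\Spec R$, and let $\Spec B\subset X^+$ be open. A free presentation of the $R$-module $B$ writes $G\otimes_RB$ as a quotient of a sum of copies of $G$, with kernel again such a quotient. Since $H^1(G)=0$, we obtain $H^1(G\otimes_RB)=0$, and $H^0(G)\otimes_RB\to H^0(G\otimes_RB)$ is surjective. So $\flop(G)=q_*p^*G$ is a sheaf, and is a quotient of $f^{+*}f_*G$.

For $G=\cO_X$ this is a quotient of $\cO_{X^+}$ of rank one, so it equals $\cO_{X^+}$. In general $G$ is a subbundle of some $\cO_X^a$, so $q_*p^*G\subseteq\cO_{X^+}^a$ is torsion-free. Hence $\flop(G)$ is the quotient of $f^{+*}f_*G$ by its torsion. This is $G^+$, because $G^+$ is globally generated and has the same sections as $G$.

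These isomorphisms are the identity on the common open set of $X$ and $X^+$. So they glue to an isomorphism $\flop(\cV)\cong\cV^+$ that respects the action of $\Lambda$. By \ref{flop exists}, $\cV^+$ is a relative tilting bundle, and $f^+_*\sEnd\cV^+=\Lambda$. By \eqref{projection}, $\flop$ is the composition of the two tilting equivalences.
\end{proof}

\subsection{Relation with the flop--flop functor}

\begin{thm}\label{main}
The twist $T_\cE$ is an autoequivalence of $\Db(\coh X)$, inverse to $\FF$. It fits into a functorial triangle
\[
\RR f_*\RR\sHom(\cE,-)\Lotimes_{\Lambda_\con}\cE\to\mathrm{Id}\to T_\cE\to .
\]
\end{thm}
\begin{proof}
By \eqref{projection}, under the tilting equivalence $\FF$ becomes $-\Lotimes_\Lambda J$, where $J:=\RR f_*\sHom(\cV,\FF(\cV))$ is a complex of bimodules. We claim that $J\cong I$.

Work first over an affine open of $Y$. By \ref{flop functor}, $\flop(\cV)=\cV^+\in\fV(X^+)$. Generators of $H^0(\cV^+)=H^0(\cV)$ give an exact sequence
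\[
0\to K\to\cO_{X^+}^a\to\cV^+\to0,
\]
and $K^\vee\in\fV(X^+)$ by \ref{V lemma}(1). Applying $\flop'$ and using \ref{flop functor}, we find that $\FF(\cV)$ is the cone of $K^+\to\cO_X^a$, where $K^+\in\fV(X)$. Now $\Ext^1(\cV,\cO_X)=0$, and so $\Ext^1(\cV,K^+)=0$ as $K^+$ is globally generated. Thus $J$ is the cone of the first map in
\begin{equation}\label{resolution}
0\to\Hom(\cV,K^+)\to\Hom(\cV,\cO_X^a)\to\Hom(\cV,\cV)=\Lambda .
\end{equation}
This sequence is exact, since its terms may be computed on the common open set. The image of its last map is $I$, since every section of $\cV$ lifts to $\cO_X^a$.

So $J$ is a torsion-free sheaf of bimodules. Over the locus where $f$ and $f^+$ are isomorphisms it is canonically $\Lambda$. As $\Lambda$ is reflexive, this identification extends to a global injection of bimodules $J\to\Lambda$. By \eqref{resolution} its image is $I$, which proves the claim.

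By \ref{flop functor}, $-\Lotimes_\Lambda I$ is therefore an equivalence that preserves $\Db(\coh\Lambda)$. Its right adjoint $\RR\sHom_\Lambda(I,-)$ is its inverse, and corresponds to $T_\cE$.

Finally, let $x\in\Db(\coh X)$ correspond to the complex of $\Lambda$-modules $M$. The sequence of bimodules $0\to I\to\Lambda\to\Lambda_\con\to0$ gives a functorial triangle
\[
\RR\sHom_\Lambda(\Lambda_\con,M)\to M\to\RR\sHom_\Lambda(I,M)\to .
\]
The first term is the complex of $\Lambda_\con$-modules $\RR f_*\RR\sHom(\cE,x)$. Applying $-\Lotimes_\Lambda\cV$ gives the required triangle.
\end{proof}

The next result is the analogue of \cite[1.6]{DW1}.

\begin{prop}\label{spherical}
The sheaf $\cE$ is perfect, and $\Lambda_\con$ is Cohen--Macaulay of dimension $n-3$ along its support. For every contracted curve $\Gamma$, we have $\Ext^t_X(\cE,\cO_\Gamma(-1))=0$ unless $t\in\{0,3\}$.
\end{prop}
\begin{proof}
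Work over an affine open. By \ref{V lemma}(1) there is an exact sequence $0\to\cV'\to\cO_X^b\to K^+\to0$ with $\cV'\in\add\cV$. Together with \eqref{resolution}, it gives a projective resolution
\[
0\to\Hom(\cV,\cV')\to\Hom(\cV,\cO_X^b)\to\Hom(\cV,\cO_X^a)\to\Lambda\to\Lambda_\con\to0 .
\]
So $\cE$ is resolved by $\cV'\to\cO_X^b\to\cO_X^a\to\cV$. The claim on $\Ext$ follows, because $\cO_\Gamma(-1)$ has no cohomology and $\Ext^1(\cV,\cO_\Gamma(-1))=0$. By Grothendieck duality $\Lambda$ is maximal Cohen--Macaulay, so $\Lambda_\con$ has depth at least $n-3$ at each closed point of its support. Its dimension is at most $n-3$, since $f$ is flopping.
\end{proof}

\begin{remark}\label{BB remark}
Over a double point of $Y$, \ref{involution} supplies the flop and the exchange of $\fV(X)$ with $\fV(X^+)$ directly. So \ref{flop functor}, \ref{main} and \ref{spherical} hold provided that each closed point of $Y$ either is a double point, or has a neighbourhood over which $f$ is admissible. This includes the setting of \cite{BB}.
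\end{remark}

\subsection{Examples}

\begin{example}\label{cone example}
Let $Y\subset\mathbb A^4$ be the cone over a smooth surface of degree $d\geq3$ in $\PP^3$ that contains the line $w_1=w_2=0$. Write its equation as $w_1g_2=w_2g_1$, and put
\[
X=\{x_0w_1=x_1g_1,\ x_0w_2=x_1g_2\}\subset\PP^1\times\mathbb A^4 .
\]
Then $X\to Y$ contracts $\PP^1\times\{0\}$ and is an isomorphism elsewhere. The Koszul complex gives $\RR f_*\cO_X=\cO_Y$ and $\omega_X\cong\cO_X$. The only singular point of $X$ is the point $x_0=0$ of the curve. So $f$ is admissible, and \ref{main intro} applies. The base has multiplicity $d$, and for $d\geq4$ its singularity is not rational.
\end{example}

\begin{example}\label{toric example}
Let $X$ and $X^+$ be the two GIT quotients of $\mathbb A^4$ by $\mathbb G_m$ acting with weights $(1,3,-2,-2)$. They are Gorenstein, and are related by a flop. The variety $X$ has a single singular point $x$, of type $\frac13(1,1,1)$. So $T^1_X$ is relatively generated, but $X$ is not a local complete intersection. The variety $X^+$ has hypersurface singularities, of transversal type $A_1$ along the whole contracted curve.

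Since $x$ is not a complete intersection point, $\dim\Ext^t(\cO_x,\cO_x)$ is not bounded by a polynomial in $t$ \cite[\S8.1]{Av}. On the other hand, let $a\in\Db(\coh X^+)$ be supported on the contracted curve. Then $\bigoplus_t\sExt^t(a,a)$ is finitely generated over $\Sym T^1_{X^+}$ \cite[\S9.1]{Av}, so $\dim\Ext^t(a,a)$ grows at most polynomially. The flop functors are the identity away from the two curves, so neither is an equivalence of bounded derived categories. Hence neither condition in \ref{admissible} can be omitted from \ref{main intro}.
\end{example}

\end{document}
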